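\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rigidity from coverings that preserve the bottom of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed manifold of negative curvature is determined, up to scale, by knowing which coverings between its covering spaces preserve the bottom of the spectrum. In particular, the bottoms of the spectra of its covering spaces determine it up to isometry. This holds in every dimension and for Schr\"odinger operators.
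\end{abstract}

\section{Introduction}

The bottom of the spectrum of the Laplacian can only go up when one passes to a covering space. Much work has gone into deciding when it stays the same, and the answers have been expressed in terms of fundamental groups. In this paper, we show that outside the range of these answers the question detects the whole geometry.

Consider a Riemannian covering, a Schr\"odinger operator $S=\Delta+V$ on its base, and the lift of $S$. We say that the covering \emph{preserves the bottom of the spectrum} if the spectra of the two operators have the same minimum. For the Laplacian and normal coverings of closed manifolds, Brooks \cite{Br1} showed that this happens exactly when the covering is amenable. Ballmann, Matthiesen and Polymerakis \cite{BMP1} proved that amenability is always sufficient. Its necessity was established under various restrictions in \cite{Br2,RT,BMP2}, and then by Polymerakis \cite{Po} whenever the bottom of the spectrum on the base lies outside the essential spectrum. An example in \cite{Po} shows that this assumption cannot be dropped. We refer to \cite{BP} for a survey.

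This leaves the question of what replaces amenability in general, and in particular how far the answer depends on the metric. To state our result, let $M$ be a closed manifold with universal covering space $X$ and fundamental group $\Gamma$, and let $S$ be a Schr\"odinger operator on $M$, with smooth real potential. For a subgroup $H$ of $\Gamma$, denote by $\lambda_0(S,H)$ the bottom of the spectrum of the lift of $S$ to $X/H$.

\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be closed manifolds of negative sectional curvature, whose fundamental groups are identified with a group $\Gamma$, and let $S_i=\Delta+V_i$ be a Schr\"odinger operator on $M_i$. Assume that
\[
\lambda_0(S_1,H')=\lambda_0(S_1,H)\quad\Longrightarrow\quad\lambda_0(S_2,H')=\lambda_0(S_2,H)
\]
for all subgroups $H'\subset H\subset\Gamma$. Then the identification of the fundamental groups is induced by a homothety $M_1\to M_2$, under which $S_2=aS_1+b$ for some constants $a>0$ and $b$.
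\end{theorem}

The converse is obvious. Thus, for any two negatively curved metrics on a closed manifold which are not homothetic, however close they are, some covering $X/H'\to X/H$ preserves the bottom of the spectrum for the first metric and not for the second. Some assumption on the manifolds is needed. For instance, all coverings between covering spaces of a torus are amenable.

\begin{corollary}\label{cor}
Let $M_i$ and $S_i$ be as above. If $\lambda_0(S_1,H)=\lambda_0(S_2,H)$ for every subgroup $H$ of $\Gamma$, then there is an isometry $M_1\to M_2$ which induces the given identification and carries $V_1$ to $V_2$.
\end{corollary}

The spectrum of the closed manifold itself does not determine it, even in constant negative curvature \cite{Vi}. Spectra of twisted Laplacians are known to distinguish certain finite coverings of a common base \cite{CP}. The closest geometric analogue of Corollary \ref{cor} is the conjecture of Burns and Katok \cite{BK} that the marked length spectrum determines a negatively curved metric. It has been proved for surfaces \cite{Cr,Ot}, when one metric is locally symmetric \cite{BCG,Ha}, and for nearby metrics \cite{GL}. Our results require no assumption on the dimension, the pinching or the distance between the metrics. They do not settle that conjecture, since we use more than the lengths of closed geodesics.

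What we use are lengths measured by Green functions. For $\lambda<\lambda_0(S,\{1\})$, let $\mathcal G_\lambda$ be the Green function of $S-\lambda$ on $X$. The \emph{Green length} of $\gamma\in\Gamma\smallsetminus\{1\}$ is
\[
L_\lambda(\gamma):=-\lim_{k\to\infty}\tfrac1k\log\mathcal G_\lambda(o,\gamma^ko),
\]
where $o\in X$ is arbitrary. We deduce Theorem \ref{main} from the following result.

\begin{theorem}\label{green}
Let $M_i$ and $S_i$ be as above. Assume that the set of pairs $(\lambda_1,\lambda_2)$ with $L^1_{\lambda_1}=L^2_{\lambda_2}$ has an accumulation point in $(-\infty,\lambda_0(S_1,\{1\}))\times(-\infty,\lambda_0(S_2,\{1\}))$. Then the conclusion of Theorem \ref{main} holds.
\end{theorem}

Theorem \ref{green} is an inverse scattering result on $X$. Its models are the boundary control method of Belishev and Kurylev \cite{BeK} and its version for asymptotically hyperbolic manifolds, due to S\'a Barreto \cite{SB}. Those arguments start from a smooth boundary, which is not available here. Instead, we transplant the Green function of $X_1$ to the complement of a ball in $X_2$, show that the resulting wave extends inside the ball, and prove that it focuses at a point.

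Several ingredients adapt known ideas. Carleman estimates at infinity in negative curvature go back to Mazzeo \cite{Ma} and to Vasy and Wunsch \cite{VW}. The transfer operator in Section \ref{S4} is used in the manner of Dolgopyat \cite{Do}. Cross ratios are recovered from lengths as in Otal's work \cite{Ot2}, and the transplantation imitates the cross theorem for separately analytic functions \cite{Si}.

Section \ref{S2} contains preliminaries. In Section \ref{S3}, we pass from coverings to Green lengths. In Section \ref{S4}, we continue the Green function to large complex energies, and in Section \ref{S5} we study unique continuation at infinity. The transplantation is carried out in Section \ref{S6}, and the proofs are completed in Section \ref{S7}.

\section{Preliminaries}\label{S2}

Manifolds are connected, and $\Delta$ is the non-negative Laplacian. We let $M=X/\Gamma$ be closed, of dimension $n\ge2$ and negative curvature. Since our statements behave in the obvious way under scaling, we assume that the curvature is at most $-1$.

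\subsection{Geometry of the universal covering space}

Fix $o\in X$, and put $r=d(o,\cdot)$ and $\overline X=X\cup\partial X$. We denote by $(x|y)_z$ the Gromov product, and omit the base point if $z=o$. The endpoint of the ray from $o$ through $x$ is $\xi_x$, and $b_\xi$ is the Busemann function with $b_\xi(o)=0$. The fixed points of $\gamma\ne1$ are $\gamma_\pm$. Let $J(x,y)=J(y,x)$ be the volume density at $x$ in polar coordinates about $y$, and let $\partial_r$ be the radial derivative in these coordinates.

Let $\mathcal S$ be the class of smooth $\Gamma$-invariant functions $f(x,y)$, or tensor fields in $x$, on $\{d(x,y)\ge1\}$, which are bounded together with each of their derivatives, and satisfy $|\nabla_yf|\le C_\kappa e^{-\kappa d}$ for every $\kappa<1/2$. By interpolation, $\mathcal S$ is closed under $\nabla_x$. It is also closed under products.

\begin{lemma}\label{class}
We have $\nabla_xd\in\mathcal S$. If $\theta$ is smooth and invariant off the diagonal and $\partial_r\theta\in\mathcal S$, then $\nabla_x\theta\in\mathcal S$. In particular, $\nabla_x\log J\in\mathcal S$.
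\end{lemma}

\begin{proof}
Let $p(x,y,u)$ be the point of $[x,y]$ at distance $u$ from $x$. In Fermi coordinates along $[x,y]$, nearby geodesics are graphs solving an equation with uniformly smooth coefficients. Its linearization is the Jacobi operator, whose Dirichlet inverse has an exponentially decaying kernel, uniformly in the length. By the implicit function theorem, each derivative of $p$ and of $d$ is bounded.

Let $Y_u=\nabla_xp+\partial_up\otimes\nabla_xd$ be the derivative of $p$ in $x$ with $d(p,y)$ held fixed. Comparison gives $|\nabla_yp|\le Ce^{-(d-u)}$ and $|Y_u|\le e^{-u}$. By interpolation, their derivatives satisfy these bounds with any rate less than $1$. Taking $\partial_up$ at $u=0$ proves the first claim. It also follows that $|\nabla_yY_u|\le C_\kappa e^{-\kappa d}$ for $\kappa<1/2$. With $f=\partial_r\theta$, the second claim follows by differentiating
\[
\nabla_x\theta=f\nabla_xd+\int_0^{d-1}Y_u^*(\nabla f)(p,y)\,du+Y_{d-1}^*(\nabla\theta)(p,y).
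\]
Finally, $\partial_r\log J=-\Delta_xd$.
\end{proof}

Integration along $[y,y']$ gives, for $f\in\mathcal S$,
\begin{equation}\label{holder}
|f(x,y)-f(x,y')|\le Ce^{-(y|y')_x/3}.
\end{equation}
If $\nabla_x\theta$ satisfies an estimate of this kind, and $p$ is at bounded distance from $[x,y]$, then integration along $[p,x]$ gives
\begin{equation}\label{additive}
\theta(x,y)=\theta(x,p)+\theta(p,y)+O(1).
\end{equation}
Here terms whose two arguments are close are to be omitted.

We will use Liverani's theorem \cite{Li} that the geodesic flow $\varphi_t$ mixes H\"older functions exponentially with respect to the Liouville probability measure. It has the following standard consequence.

\begin{lemma}\label{mixing}
For each H\"older exponent $\alpha'$ there is $\delta>0$ with the following property. If $a$ is supported in a unit ball at distance at least $1$ from $y\in X$, and $Q\in C^{\alpha'}(SM)$, then
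\[
\Big|\int a(z)Q(\varphi_t\nabla_zd(z,y))\,dz-\int a\int Q\Big|\le Ce^{-\delta t}\|a\|_{C^1}\|Q\|_{C^{\alpha'}}\qquad(t\ge0).
\]
\end{lemma}

\begin{proof}
The vectors $\nabla_zd(z,y)$ form a uniformly smooth transversal to the strong stable foliation. The holonomy to a parallel transversal at distance $\eps$ has Jacobian $1+O(\eps^c)$. Hence, averaging over such transversals changes the integral by $O(\eps^c)\|a\|_{C^1}\|Q\|_{C^{\alpha'}}$. It produces a density on $SM$ of $C^1$ norm $O(\eps^{-n})\|a\|_{C^1}$. Apply exponential mixing, with $\eps=e^{-c't}$ and $c'$ small.
\end{proof}

\subsection{Green functions below the spectrum}

We abbreviate $\lambda_0(H)=\lambda_0(S,H)$ and $\bar\lambda=\lambda_0(\{1\})$. For $\lambda<\bar\lambda$, put $g_\lambda(\gamma)=\mathcal G_\lambda(o,\gamma o)$ for $\gamma\ne1$, and $g_\lambda(1)=1$. The function $g_\lambda$ is square-summable. As a Laplace transform of the heat kernel, it is increasing and logarithmically convex in $\lambda$. The series
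\[
Z_H(\lambda):=\sum_{h\in H}g_\lambda(h)
\]
converges exactly when $S-\lambda$ has a positive Green function on $X/H$. Thus it converges for $\lambda<\lambda_0(H)$ and diverges for $\lambda>\lambda_0(H)$. We refer to \cite{Pi,Su} for these facts.

We recall why $\mathcal G_\lambda$ stays finite as $\lambda\uparrow\bar\lambda$. Otherwise, $S-\bar\lambda$ has a unique positive solution $f$ up to scale, and the normalized Green functions converge to $f(x)f(y)$. Then $f$ is $\Gamma$-invariant, so that $\bar\lambda=\lambda_0(\Gamma)$. This contradicts \cite{Po}, since $\Gamma$ is not amenable. The Harnack inequality and the maximum principle now give
\begin{equation}\label{super}
g_\lambda(\gamma\delta)\ge c\,g_\lambda(\gamma)g_\lambda(\delta),
\end{equation}
with $c$ uniform as $\lambda\uparrow\bar\lambda$. Ancona's inequality \cite{An} states that the reverse estimate holds when $(\gamma^{-1}o|\delta o)$ is bounded, locally uniformly in $\lambda<\bar\lambda$. In particular, $g_\lambda(\gamma^k)\asymp e^{-kL_\lambda(\gamma)}$. The Green length is positive and invariant under conjugation. It is concave and non-increasing in $\lambda$.

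\begin{lemma}\label{analytic}
The function $\lambda\mapsto L_\lambda(\gamma)$ is real analytic on $(-\infty,\bar\lambda)$, with non-zero derivative.
\end{lemma}

\begin{proof}
Let $\psi$ be the multiple of $b_{\gamma_-}-b_{\gamma_+}$ with $\psi\circ\gamma=\psi+1$. The operator $S_t=e^{-t\psi}Se^{t\psi}$ descends to $X/\langle\gamma\rangle$, where it differs from $S$ by a first order operator whose coefficients vanish at infinity. Since $\lambda_0(\langle\gamma\rangle)=\bar\lambda$ by amenability, the spectrum of $S_t$ is discrete outside $[\bar\lambda,\infty)$.

Let $t=L_\lambda(\gamma)$, and let $K_\pm$ be the Martin kernels of $S-\lambda$ with poles $\gamma_\pm$ \cite{An}. The functions $f_\pm=e^{\mp t\psi}K_\pm$ descend to the quotient. They are square-integrable, being comparable to $\mathcal G_\lambda(\cdot,o)$ at infinity of a fundamental domain. They are positive $\lambda$-eigenfunctions of $S_t$ and $S_t^*$, respectively. Any real $\lambda$-eigenfunction $f$ of $S_t$ satisfies $(S_t-\lambda)|f|\le0$. Pairing with $f_-$ gives equality, so $f$ has no zeros. Since also $\langle f_+,f_-\rangle\ne0$, the eigenvalue is algebraically simple.

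Hence, the eigenvalue extends to an analytic function $E(t)$, and $E(L_\mu(\gamma))=\mu$ for $\mu$ near $\lambda$. As $L_\mu(\gamma)$ is locally Lipschitz, $E'\ne0$, and the claim follows.
\end{proof}

\section{Coverings and Green lengths}\label{S3}

The aim of this section is to reduce Theorem \ref{main} to Theorem \ref{green}.

\begin{proposition}\label{reduction}
The assumption of Theorem \ref{main} implies that of Theorem \ref{green}.
\end{proposition}

By a \emph{Schottky group} we mean a convex cocompact, non-abelian free subgroup of $\Gamma$. Its limit set is nowhere dense. Hence, every $\gamma\ne1$ has a conjugate whose fixed points avoid the limit sets of two given Schottky groups.

\begin{lemma}\label{exists}
There is a Schottky group $A$ with $\lambda_0(A)<\bar\lambda$.
\end{lemma}

\begin{proof}
Choose $a_1,a_2\in\Gamma$ and open sets $O_1,O_2\subset\overline X$ with disjoint closures, such that $a_i^j(\overline X\smallsetminus O_i)\subset O_i$ for $j\ne0$. For each $\gamma$, the point $\gamma^{-1}o$ has uniformly bounded Gromov product with all points of one of the $O_i$. For this $i$, put $a_\gamma=\gamma a_i\gamma^{-1}$, and observe that $\gamma O_i\subset\{x:(x|\gamma o)\ge r(\gamma o)-C\}$.

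Consider an annulus $\mathcal A=\{R\le r<R+1\}$. Among the orbit points within distance $\operatorname{diam}M$ of $\mathcal A$, choose a maximal $C'$-separated set $Fo$. If $C'$ is large, independently of $R$, then the sets above are pairwise disjoint for $\gamma\in F$. By ping-pong, the $a_\gamma$ with $\gamma\in F$ freely generate a Schottky or cyclic group $A$. From (\ref{super}),
\[
g_\lambda(a_{\gamma_1}\cdots a_{\gamma_m})\ge c^m g_\lambda(\gamma_1)g_\lambda(\gamma_1^{-1}\gamma_2)\cdots g_\lambda(\gamma_{m-1}^{-1}\gamma_m)g_\lambda(\gamma_m^{-1}).
\]
Assume that the lemma fails. Then $Z_A(\lambda)<\infty$, so the symmetric positive matrix $(g_\lambda(\gamma^{-1}\gamma'))_{\gamma,\gamma'\in F}$ has norm at most $1/c$. By the Harnack inequality, $\|1_{\mathcal A}(S-\lambda)^{-1}1_{\mathcal A}\|\le C$, uniformly in $R$ and as $\lambda\uparrow\bar\lambda$. Therefore, $1_{\mathcal A}\le C(S-\bar\lambda)$ as quadratic forms.

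Adding these inequalities, we find that $S-\bar\lambda\ge c/\rho$ on functions supported in any annulus of width $\rho\ge1$. Localization by a radial quadratic partition of unity at scale $\rho$ gives $S-\bar\lambda\ge c/\rho-C/\rho^2$ on $X$. For large $\rho$, this contradicts the definition of $\bar\lambda$.
\end{proof}

\begin{lemma}\label{free}
Let $A,B$ be Schottky groups, and let the fixed points of $\gamma$ avoid their limit sets. Then $\langle A,\gamma^kB\gamma^{-k}\rangle$ is a Schottky group for large $k$. Let $A'$ be a non-trivial subgroup of $A$ and put $H=\langle A',\gamma^kB\gamma^{-k}\rangle$. Then $Z_H(\lambda)$ converges if the quantity
\[
Z_{A'}(\lambda)Z_B(\lambda)e^{-2kL_\lambda(\gamma)}
\]
is less than $1/C$, and diverges if it exceeds $C$. The constant $C$ is independent of $k$ and locally uniform in $\lambda<\bar\lambda$.
\end{lemma}

\begin{proof}
The groups act freely and properly discontinuously off their limit sets. Hence, for large $k$, the words $a_1\gamma^kb_1\gamma^{-k}a_2\cdots$ with non-trivial letters trace uniform quasi-geodesics. This gives the first claim and shows that $H$ is a free product. By (\ref{super}) and Ancona's inequality, $g_\lambda$ is multiplicative along these words, up to a bounded factor for each letter. Thus $Z_H$ is bounded above and below by geometric series whose ratios are comparable to the stated quantity.
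\end{proof}

\begin{lemma}\label{order}
Under the assumption of Theorem \ref{main}, let $A,B$ be Schottky groups with $\lambda_0(S_1,A)<\lambda_0(S_1,B)$. Then $\lambda_0(S_2,A)\le\lambda_0(S_2,B)$.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $A$ has a normal subgroup $A'$ with quotient $\mathbb Z^3$. By amenability, $\lambda_0(S_i,A')=\lambda_0(S_i,A)$ for $i=1,2$.

Put $\lambda=\lambda_0(S_1,A)$. We claim that $S_1-\lambda$ has a positive Green function on $X_1/A'$. Let $f$ be a positive solution on $X_1/A$. The claim means that $X_1/A'$, weighted by $f^2$, is non-parabolic. Choose a compact smooth domain in $X_1/A$ whose fundamental group maps onto $\mathbb Z^3$. Its preimage is a connected $\mathbb Z^3$-covering of a compact manifold, and hence is non-parabolic with Neumann boundary conditions. Restricting the Dirichlet integral to this preimage proves the claim.

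Thus $Z_{A'}(\lambda)$ and $Z_B(\lambda)$ are finite for $S_1$. By Lemma \ref{free}, so is $Z_H(\lambda)$ for $H=\langle A',\gamma^kB\gamma^{-k}\rangle$, with suitable $\gamma$ and $k$. Therefore, $\lambda_0(S_1,H)=\lambda_0(S_1,A')$. The assumption yields $\lambda_0(S_2,A')=\lambda_0(S_2,H)\le\lambda_0(S_2,B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Let $A$ be a Schottky group with $\lambda_0(S_2,A)<\lambda_0(S_2,\{1\})$. The assumption, applied to $\{1\}\subset A$, gives the same strict inequality for $S_1$. For the moment, let $S$ be either operator, and put $\mu=\lambda_0(A)$.

First, $Z_A(\mu)=\infty$. Indeed, the sums $z_k(\lambda)$ of $g_\lambda$ over the words of length $k$ in a free basis satisfy $z_{k+l}\le Cz_kz_l$. If $z_k(\mu)\to0$, then $Cz_k(\lambda)<1$ for some $k$ and some $\lambda>\mu$. This gives $Z_A(\lambda)<\infty$, which is impossible.

Second, $\sum_Ag_\mu^p<\infty$ for $p>1$. To see this, write $\mu=\lambda/p+(1-1/p)\lambda'$ with $\lambda<\mu<\lambda'<\bar\lambda$. Logarithmic convexity and the boundedness of $g_{\lambda'}$ give $g_\mu^p\le Cg_\lambda$. For cyclically reduced words $h$, we have $g_\mu(h)\asymp e^{-L_\mu(h)}$, and any word becomes cyclically reduced after appending a suitable letter. Hence,
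\begin{equation}\label{crit}
\sum_{h\text{ cyclically reduced}}e^{-pL_\mu(h)}<\infty\quad\Longleftrightarrow\quad p>1.
\end{equation}

Now let the fixed points of $\gamma$ avoid the limit set of $A$. Put $A(\gamma,k)=\langle A,\gamma^kA\gamma^{-k}\rangle$ and $\mu_k=\lambda_0(A(\gamma,k))$. The function $Z_A$ is continuous below $\mu$ and increases to infinity. Lemma \ref{free} therefore shows that $\mu_k<\mu$, that $\mu_k\to\mu$, and that
\[
\log Z_A(\mu_k)=kL_{\mu_k}(\gamma)+O(1)=kL_\mu(\gamma)+o(k).
\]

Write $L^i$ for the Green length of $S_i$ at $\lambda_0(S_i,A)$. Let $\delta$ be another such element, and let $p,q$ be positive integers with $pL^1(\gamma)<qL^1(\delta)$. Then $\lambda_0(S_1,A(\gamma,pk))<\lambda_0(S_1,A(\delta,qk))$ for large $k$. Lemma \ref{order} gives the weak inequality for $S_2$, whence $pL^2(\gamma)\le qL^2(\delta)$. Since $\gamma$ and $\delta$ may be interchanged and are arbitrary up to conjugation, $L^1$ and $L^2$ are proportional. By (\ref{crit}), they are equal.

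This conclusion applies to each $A(\gamma,k)$ in place of $A$. The corresponding pairs of bottoms accumulate at $(\lambda_0(S_1,A),\lambda_0(S_2,A))$.
\end{proof}

\section{Green functions at complex energies}\label{S4}

Throughout the rest of the paper, we write $s=\sigma+i\tau$, $P_s=S+s^2$, $\alpha=1/4$ and
\[
\Omega=\{s:\sigma>-\eps_0,\ |s|>C_0\}.
\]
We will decrease $\eps_0\in(0,\alpha/16)$ and increase $C_0$ finitely many times. The aim of this section is the following result.

\begin{proposition}\label{complex}
The Green function $G_s=\mathcal G_{-s^2}$ extends holomorphically to $s\in\Omega$, as a symmetric invariant fundamental solution of $P_s$. For $d=d(x,y)\ge3$, it has the form
\begin{equation}\label{form}
G_s=c_ns^{(n-3)/2}e^{-sd}J^{-1/2}e^{\vartheta_s},
\end{equation}
where $|\vartheta_s|\le Cd/|s|$, $|\nabla_x\vartheta_s|\le C/|s|$, and $|\nabla_x\vartheta_s(x,y)-\nabla_x\vartheta_s(x,y')|\le C|s|^{-1}e^{-\alpha(y|y')_x}$.
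\end{proposition}

\subsection{The parametrix}

Fix a large integer $N$. In this section, $f\lesssim g$ means $|f|\le C_N|s|^Cg$, where the exponent is independent of $N$.

Hadamard's parametrix of order $N$ \cite[Section 17.4]{Ho} is a finite sum of Bessel kernels multiplied by the heat coefficients. These coefficients are smooth on $X\times X$ and symmetric \cite{Mo}. Off the diagonal, the asymptotic expansion of the Bessel kernels gives the formal series $c_ns^{(n-3)/2}\exp(-sd+\sum_{j\ge0}s^{-j}\theta_j)$. The $\theta_j$ are symmetric, $\theta_0=-\frac12\log J$, and
\begin{equation}\label{transport}
2\partial_r\theta_{j+1}=\sum_{k+l=j}\nabla\theta_k\cdot\nabla\theta_l-\Delta\theta_j-\delta_{j0}V.
\end{equation}
By Lemma \ref{class} and induction, $\nabla_x\theta_j\in\mathcal S$. Let $\chi(d)$ be a cutoff which vanishes for $d\le1$ and equals $1$ for $d\ge2$, and put
\[
W=c_ns^{(n-3)/2}\exp\Big(-sd+(1-\chi)\log(1+sd)+\chi\sum_{j\le N}s^{-j}\theta_j\Big).
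\]
This function is symmetric, nowhere zero and $C^2$ on $X\times X$. For $|\sigma|\le2$ and $R\ge0$, it satisfies
\begin{equation}\label{mass}
\int_{R\le d(w,p)\le R+1}|W(w,p)|^2dw\lesssim e^{-2\sigma R+C_NR/|s|}.
\end{equation}

Glue Hadamard's parametrix to $W$ in $2\le d\le3$. This gives a kernel $E$, holomorphic in $s$, with $E=W$ for $d\ge3$ and $|E|+|\nabla_xE|\lesssim d^{1-n}e^{-\sigma d}$ for $d\le3$. With $P_s$ acting in $x$, we have
\[
P_sE=\delta_y+eW,\qquad P_sW=(e+\omega)W.
\]
Here $\omega\lesssim1$ is supported in $d\le3$, while $f=|s|^Ne$, $f=|s|^N\nabla_xe$ and $f=\nabla_x\log W$ satisfy
\begin{equation}\label{fbound}
f\lesssim1,\qquad\nabla_yf\lesssim e^{-d/3}\qquad\text{on }X\times X.
\end{equation}

Let $\mathcal Q$ be the space of bounded invariant Borel functions $q(x,y)$ with finite norm $\|q\|=\|q\|_\infty+[q]$, where $[q]$ is the least constant such that
\begin{align*}
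|q(x,y)-q(x,y')|&\le[q]\,e^{-\alpha d(x,y)}&&\text{if }d(y,y')\le1,\\
|q(x,y)-q(x',y)|&\le[q]\,d(x,x')^\alpha&&\text{if }d(x,x')\le1,\ d(x,y)\ge5.
\end{align*}
It is closed under products. Summation along $[y,y']$ gives $|q(x,y)-q(x,y')|\le C[q]e^{-\alpha(y|y')_x}$ for all $y,y'$. Letting $y'$ tend to infinity, we obtain a H\"older function $Q$ on $SM$, of norm $O(\|q\|)$, with
\begin{equation}\label{Q}
q(x,y)=Q(\nabla_xd(x,y))+O([q]e^{-\alpha d(x,y)}).
\end{equation}

\subsection{An oscillatory integral}

The integrals which correct the parametrix cease to converge absolutely near the imaginary axis. The next lemma deals with this.

\begin{lemma}\label{osc}
Let $p\in X$ and $q\in\mathcal Q$, and let $A$ satisfy $|A|\le1$ and $|\nabla A(w)|\le e^{-\alpha d(w,p)}$. Then the integral $\int A(w)W(w,p)^2q(w,p)\,dw$ extends holomorphically from $1<\sigma<2$ to $\Omega\cap\{\sigma<2\}$, where it is $\lesssim\|q\|$.
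\end{lemma}

\begin{proof}
It suffices to work in $\kappa<|\tau|<3\kappa$, with $\kappa$ large. Let $\delta\le\alpha$ be as in Lemma \ref{mixing}, and put $T=4\delta^{-1}\log\kappa$. We take $\eps_0\le\delta/16$, so that $|e^{-2sT}|\le\kappa^{1/2}$.

Let $\psi(x,z)\ge0$ be smooth, invariant and supported in $d\le1$, with $\int\psi(x,z)dx=1$. Let $\eta$ be a cutoff vanishing on $(-\infty,3]$ and equal to $1$ on $[4,\infty)$. Define
\[
\mathcal Lq(x,y)=\int\psi(x,z)\,\eta(d(w,y)-T)\frac{W(w,y)^2}{W(x,y)^2}\,q(w,y)\,dw,
\]
where $z$ is the point of $[w,y]$ at distance $T$ from $w$. In polar coordinates about $y$,
\[
W(w,y)^2dw=e^{-2sT}(1+O(T/\kappa))\,W(z,y)^2dz.
\]
The function $a(z)=\psi(x,z)\eta(d(z,y))W(z,y)^2/W(x,y)^2$ is bounded and has $C^1$ norm $O(\kappa)$. A radial integration by parts gives $\int a=O(1/\kappa)$. By (\ref{Q}) and Lemma \ref{mixing},
\[
\|\mathcal Lq\|_\infty\le C\kappa^{1/2}\big(T\kappa^{-1}\|q\|_\infty+\kappa e^{-\delta T}\|q\|\big).
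\]
Differentiating the kernel of $\mathcal L$ in $x$ costs a factor $O(\kappa)$. Differentiating it in $y$ costs $O(\kappa e^{-d(x,y)/3})$, by (\ref{holder}) and symmetry. Since $d(w,y)\ge d(x,y)+T-1$, it follows that
\[
[\mathcal Lq]\le C\kappa^{1/2}\big(\kappa\|q\|_\infty+e^{-\alpha T}[q]\big).
\]
Thus $\mathcal L$ has norm at most $1/2$ with respect to $\|q\|_\infty+\kappa^{-2}[q]$.

Put $A^*(w)=\eta(d(w,p)-T)\int\psi(x,z)A(x)dx$, with $z$ defined by $y=p$. For $\sigma>1$, Fubini's theorem gives
\[
\int AW^2q=\int(A-A^*)\,W^2\,(1-\mathcal L)^{-1}q.
\]
Since $|A-A^*|\le Ce^{-\alpha(d(w,p)-T)}$, the right-hand side converges on the whole region, by (\ref{mass}), and satisfies the asserted bound.
\end{proof}

For $q\in\mathcal Q$ and $\sigma\ge1$, define
\begin{align*}
\theta_q(x,y)&=W(x,y)^{-1}\int E(x,w)W(w,y)q(w,y)\,dw,\\
\mathcal Rq(x,y)&=W(x,y)^{-1}\int\big(e(x,w)W(x,w)-e(x,y)E(x,w)\big)W(w,y)q(w,y)\,dw.
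\end{align*}
Then
\begin{equation}\label{linear}
P_s(W\theta_q)=W(q+\mathcal Rq+e\theta_q).
\end{equation}

\begin{lemma}\label{operators}
These functions extend holomorphically to $\Omega$, and
\[
\theta_q\lesssim(1+d)\|q\|,\qquad\|\nabla_x\theta_q\|\lesssim\|q\|,\qquad\|\mathcal Rq\|\lesssim|s|^{-N}\|q\|.
\]
\end{lemma}

\begin{proof}
Split the integrals by a cutoff $\chi_1(d(x,w))$ which vanishes on $[0,3]$ and equals $1$ on $[4,\infty)$. In the near parts, the kernels have $L^1$ norm $\lesssim1$, and their $y$-derivatives have $L^1$ norm $\lesssim e^{-d(x,y)/3}$. For $\mathcal R$, there is an extra factor $|s|^{-N}$. The far parts of $\nabla_x\theta_q$ and $|s|^N\mathcal Rq$ have the form
\[
I(x,y)=\int\chi_1\,\big(f(x,w)-f(x,y)\big)\,\mathcal N\,q(w,y)\,dw,\qquad\mathcal N=\frac{W(x,w)W(w,y)}{W(x,y)},
\]
with $f$ as in (\ref{fbound}).

Put $D=d(x,y)$. Decompose $I=\sum I_j$, over integers $0\le j\le D+1$, by a partition of unity at unit scale in the variable $(w|y)_x$. We keep this partition fixed when $y$ is moved by at most $1$. Let $p_j\in[x,y]$ be at distance $\min(j,D)$ from $x$, and put $\rho=d(w,p_j)$. On the $j$-th piece, $p_j$ is at bounded distance from all three sides of the triangle $xwy$, and the gradient of the partition function is $O(e^{-\rho/3})$.

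Suppose that $\sigma<2$, and write the integrand of $I_j$ as $A_j(w)W(w,p_j)^2q(w,y)$. From (\ref{holder}), (\ref{additive}), (\ref{fbound}) and the symmetry of $W$, we obtain
\[
|A_j|+e^{\rho/3}|\nabla_wA_j|\lesssim e^{-j/3},\qquad|\nabla_yA_j|+e^{\rho/3}|\nabla_w\nabla_yA_j|\lesssim e^{-D/3}.
\]
Moreover, $q(w,y)=q(w,p_j)+O([q]e^{-\alpha\rho})$. We apply Lemma \ref{osc} to the first term and (\ref{mass}) to the second. This gives the continuation and the bound $I_j\lesssim e^{-j/3}\|q\|$. If $d(y,y')\le1$, then $q(w,y)-q(w,y')=O([q]e^{-\alpha(D-j+\rho)})$. Hence,
\[
I(x,y)-I(x,y')\lesssim\|q\|\sum_j\big(e^{-D/3}+e^{-j/3}e^{-\alpha(D-j)}\big)\lesssim e^{-\alpha D}\|q\|.
\]
If $\sigma\ge1$, then $\mathcal N\lesssim e^{-\rho}/\max(1,J(w,p_j))$, because $d(x,w)+d(w,y)-D\ge\max(0,2\rho-C)$. The same bounds then follow by taking absolute values.

The estimate for $\theta_q$ is obtained in the same way, without the factors $e^{-j/3}$. It remains to check H\"older continuity in $x$. The $x$-derivative of $\mathcal Rq$ is a combination of integrals of the types already treated. For $\nabla_x\theta_q$, we use elliptic regularity: (\ref{linear}) persists by analytic continuation, and for $d\ge3$ it reads $\Delta\theta_q=2\nabla\log W\cdot\nabla\theta_q+q+\mathcal Rq$.
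\end{proof}

\begin{proof}[Proof of Proposition \ref{complex}]
Put $G=E+W(e^{\theta_q}-1)$. By (\ref{linear}), the equation $P_sG=\delta_y$ is equivalent to
\[
q=-e-\mathcal Rq+\nabla_x\theta_q\cdot\nabla_x\theta_q+\omega\,(e^{-\theta_q}-1+\theta_q).
\]
Choose $N$, and then $C_0$, large. By Lemma \ref{operators}, the right-hand side is a contraction of the ball $\|q\|\le|s|^{-N/2}$. Its fixed point is holomorphic in $s$. For $d\ge3$, we have $G=We^{\theta_q}$, which has the form (\ref{form}), with
\begin{equation}\label{first}
\nabla_x\vartheta_s=s^{-1}\nabla_x\theta_1+O(|s|^{-2}).
\end{equation}
For large real $s$, the difference $G(\cdot,y)-\mathcal G_{-s^2}(\cdot,y)$ is a square-integrable solution, and so it vanishes. Symmetry follows by analytic continuation.
\end{proof}

\subsection{Martin and Na\"im kernels}

Define
\[
K_s(x,y)=\frac{G_s(x,y)}{G_s(o,y)},\qquad\Theta_s(x,y)=\frac{G_s(x,y)}{G_s(x,o)G_s(o,y)}.
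\]
We consider $K_s$ for $x$ in a compact set and $y$ far from $o$. We consider $\Theta_s$ for $(x|y)$ bounded and both points far from $o$. Let $F$ be either kernel. Integrating the estimates of Proposition \ref{complex} and (\ref{holder}) along $[o,x]$ gives
\begin{equation}\label{kernels}
|F|^{\pm1}\le C|s|^Ce^{C|\sigma|},\qquad|F(x,y)-F(x,y')|\le C|s|^Ce^{C|\sigma|}e^{-\alpha(y|y')}.
\end{equation}
Thus the kernels extend continuously to the boundary. The same integration shows that they have logarithms which are holomorphic in $s$, and that, locally uniformly,
\begin{equation}\label{asymp}
\log K_s(x,\xi)=-sb_\xi(x)+O(1),\qquad\log\Theta_s(\xi,\eta)=2s(\xi|\eta)-\tfrac{n-3}2\log s+O(1).
\end{equation}

The formula $L_{-s^2}(\gamma)=-\log K_s(\gamma^{-1}o,\gamma_+)$ extends the Green length to $s\in\Omega$. By (\ref{transport}) and (\ref{first}),
\begin{equation}\label{length}
L_{-s^2}(\gamma)=s\ell(\gamma)+\tfrac12j(\gamma)+\frac1{2s}\Big(b(\gamma)+\int_\gamma V\Big)+O(|s|^{-2}).
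\end{equation}
Here $\ell(\gamma)$ is the length of the closed geodesic of $\gamma$, $j(\gamma)$ is the logarithm of its unstable Jacobian, and $b(\gamma)$ depends only on the metric.

\begin{lemma}\label{L2}
Let $s\in\Omega$ and $|\sigma|\le1$. Then $\sum_{r(\gamma o)\ge3}|G_s(\gamma o,o)|^2<\infty$ if and only if $\sigma>0$.
\end{lemma}

\begin{proof}
Write $G=G_s(\cdot,o)$ and $F(R)=-\tau^{-1}\Im\int_{r=R}\overline G\,\partial_rG$. By (\ref{form}), $F(R)\asymp\int_{r=R}|G|^2$. The divergence theorem gives $F'(R)=-2\sigma\int_{r=R}|G|^2$. Thus $F$ is integrable at infinity exactly when $\sigma>0$. Since $\nabla\log G$ is bounded, this proves the claim.
\end{proof}

\section{Unique continuation at infinity}\label{S5}

In this section, we show that a solution of $P_sw=0$ is controlled by its leading coefficient at infinity. We begin with a Carleman estimate. Functions may take values in a Hilbert space.

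\begin{lemma}\label{carleman}
Let $\phi$ be smooth and real on an open subset of $X$, and let $0<\mu_0\le1$. Put $\varrho=|\nabla\phi|$, $\nu=\nabla\phi/\varrho$, $\mu=\varrho-|\sigma|$ and $\Lambda=\mu(\varrho^2+\tau^2)$. Assume that $\mu\ge\mu_0$, and that for a function $0\le k\le\varrho^2/4$ we have
\begin{gather*}
\Hess\phi\ge\tfrac14\varrho\,(g-\nu\otimes\nu)-k\,\nu\otimes\nu,\\
\mathcal E:=k\Big(\varrho^2+\frac{\sigma^2\tau^2}{\varrho^2}\Big)+\frac{k+\varrho}{\varrho^2}|\Delta\phi|^2+|\Delta\varrho|+|\Delta^2\phi|\le\frac{\mu_0\Lambda}{64}.
\end{gather*}
Then $\mu_0|s|\,\|e^\phi u\|_{L^2}\le4\|e^\phi(\Delta+s^2)u\|_{L^2}$ for all compactly supported $u$.
\end{lemma}

\begin{proof}
With $v=e^\phi u$, we have $e^\phi(\Delta+s^2)u=Av+Bv$, where
\[
A=2\nabla\phi\cdot\nabla-\Delta\phi+2i\sigma\tau,\qquad B=\Delta-\varrho^2+\sigma^2-\tau^2.
\]
The operator $A$ is skew-symmetric and $B$ is symmetric. Computing their commutator gives
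\begin{equation}\label{comm}
\|Av+Bv\|^2=\|Av\|^2+\|Bv\|^2+\int4\Hess\phi(\nabla v,\overline{\nabla v})+\big(4\Hess\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi\big)|v|^2.
\end{equation}
Let $\nabla_\perp$ be the part of the gradient orthogonal to $\nu$. The last integrand is at least
\[
\varrho|\nabla_\perp v|^2-4k\big(|\partial_\nu v|^2+\varrho^2|v|^2\big)-|\Delta^2\phi||v|^2.
\]
We have $\int\varrho|\nabla v|^2=\Re\langle\Delta v,\varrho v\rangle-\frac12\int\Delta\varrho\,|v|^2$ and $2\varrho\,\partial_\nu v=Av+(\Delta\phi-2i\sigma\tau)v$. Since $\varrho(\varrho^2-\sigma^2)(1+\tau^2/\varrho^2)\ge\Lambda$, it follows that
\[
\int\varrho|\nabla_\perp v|^2\ge\int\Big(\Lambda-\frac{|\Delta\phi|^2}{2\varrho}-\frac{|\Delta\varrho|}2\Big)|v|^2-\varrho|Bv||v|-|\tau||Av||v|-\frac{|Av|^2}{2\varrho}.
\]
We use only the fraction $\theta=\mu_0/4$ of the non-negative left-hand side. The remaining terms are estimated by
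\begin{align*}
\theta\varrho|Bv||v|+\theta|\tau||Av||v|+\theta|Av|^2/2\varrho&\le|Bv|^2+\tfrac38|Av|^2+\tfrac14\theta\Lambda|v|^2,\\
4k|\partial_\nu v|^2&\le\tfrac12|Av|^2+2k\varrho^{-2}\big(|\Delta\phi|^2+4\sigma^2\tau^2\big)|v|^2.
\end{align*}
Therefore, $\|Av+Bv\|^2\ge\int(\frac34\theta\Lambda-8\mathcal E)|v|^2\ge\frac1{16}\mu_0^2|s|^2\|v\|^2$.
\end{proof}

Given $R$ and $y$ with $r(y)\ge2R$, put $U(y)=\{x:(x|y)>r(y)-R\}$. Its set of limit points in $\partial X$ is called the \emph{shadow} of $y$.

\begin{proposition}\label{three}
For each $\eta\in(0,1)$, there are $R$, $C$ and $\mu_0>0$ with the following property. Let $s\in\Omega$ with $\sigma\ge-\mu_0$ and $|s|\ge C$, and let $r(y)\ge2R$ and $0<\delta\le1$. Put $u=r-r(y)+R$. If
\[
|P_sw|\le|w|\quad\text{and}\quad|w|\le(\delta+e^{-\alpha u/4})\,|G_s(\cdot,o)|\quad\text{on }U(y),
\]
then $|w(y)|\le C|s|^{n/2}\delta^{1-\eta}|G_s(y,o)|$.
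\end{proposition}

\begin{proof}
Put $\mu_0=\eta\alpha/40$, $\delta=e^{-N}$ and $t(x)=(x|y)-r(y)+R$, so that $0<t\le u$ on $U(y)$. Let $\psi$ increase from $0$ to $1$ on $[2,3]$, and be constant elsewhere. For $R\ge5$, by (\ref{holder}), the derivatives of $\psi(t)$ of orders one to four are $O(e^{-u/3})$. Consider
\[
\phi=(|\sigma|+2\mu_0)r+N\big(\psi(t)-A_0e^{-\eps u}\big),
\]
and put $m=2\mu_0+NA_0\eps e^{-\eps u}$. We choose $\eps$ small, and then $A_0$ so large that the derivatives of $N\psi(t)$ are at most $\eps^2m$. Then $m/2\le\mu\le2m$. Since $\Hess r\ge g-dr\otimes dr$, the assumption on the Hessian in Lemma \ref{carleman} holds with $k=C\eps\mu$, and $\mathcal E\le C\eps\Lambda+C\varrho$. As $\Lambda\ge\mu_0\varrho|s|$, that lemma applies for large $|s|$, uniformly in $N$ and $y$. Finally, choose $R\ge5$ with $A_0e^{-\eps(R-1)}\le\eta/2$.

Let $\Psi=e^{(|\sigma|+2\mu_0)r}|G_s(\cdot,o)|$. By (\ref{form}) and (\ref{additive}), the $L^2$ norm of $\Psi$ on $U(y)\cap\{u\le l\}$ is at most $Ce^{5\mu_0l}\Psi(y)$. Put $l=4N/\alpha+R+1$. Let $\chi$ be the product of a cutoff which rises from $0$ to $1$ in $1\le t\le2$, and one which falls from $1$ to $0$ in $l\le u\le l+1$. We apply Lemma \ref{carleman} to $\chi w$, absorbing $V$ and $\chi P_sw$ on the left.

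By interior estimates on balls of radius $1/|s|$, $\nabla w/|s|$ satisfies the same bound as $w$, up to a constant. In the first transition region, $\psi(t)=0$, so $e^\phi|w|\le2\Psi$. In the second, $e^\phi|w|\le2\delta e^N\Psi=2\Psi$. Therefore,
\[
\|e^\phi\chi w\|_{L^2}\le Ce^{5\mu_0l}\Psi(y)\le Ce^{\eta N/2}\Psi(y).
\]
Near $y$, we have $\chi=1$ and $\psi(t)-A_0e^{-\eps u}\ge1-\eta/2$. The interior estimate on $B(y,1/|s|)$ completes the proof.
\end{proof}

We shrink $\Omega$ so that Proposition \ref{three} holds on it with $\eta=1/4$. A solution $w$ of $P_sw=0$, defined near a part of $\partial X$, is called \emph{outgoing} if $v=w/G_s(\cdot,o)$ satisfies
\[
|v|\le B,\qquad|v(y)-v(y')|\le Be^{-\alpha(y|y')/2}
\]
for some $B$. We denote the least such $B$ by $\|w\|_*$. The boundary value $\widehat w$ of $v$ is the \emph{far field} of $w$. By (\ref{kernels}), $G_s(x,\cdot)$ is outgoing with far field $K_s(x,\cdot)$. Likewise, $K_s(\cdot,\xi)$ is outgoing away from $\xi$, with far field $\Theta_s(\cdot,\xi)$. If $w$ is outgoing on $U(y)$, then Proposition \ref{three} gives
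\begin{equation}\label{interp}
|v(y)|\le C|s|^{n/2}\,\|w\|_*^\eta\,\sup|\widehat w|^{1-\eta},
\end{equation}
where the supremum is taken over the shadow of $y$.

Let $w$ be outgoing outside a ball. Let $\chi$ be a cutoff which vanishes near that ball and equals $1$ near infinity, and put $f=P_s(\chi w)$. Then
\begin{equation}\label{repr}
\chi w=\int G_s(\cdot,z)f(z)\,dz,\qquad\widehat w(\xi)=\int K_s(z,\xi)f(z)\,dz.
\end{equation}
Indeed, $v$ solves an elliptic equation without a term of order zero, so $\nabla v=O(e^{-\alpha r/2})$. Hence, by (\ref{form}), the boundary terms in Green's formula tend to zero.

Denote by $\mathcal H_s$ the space of solutions of $P_su=0$ on $X$, with the topology of locally uniform convergence.

\begin{lemma}\label{runge}
If a compactly supported distribution $f$ annihilates all $K_s(\cdot,\xi)$, then $f=P_sh$ with $h$ compactly supported. In particular, the $K_s(\cdot,\xi)$ span a dense subspace of $\mathcal H_s$.
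\end{lemma}

\begin{proof}
The function $h=\int G_s(\cdot,z)f(z)dz$ is outgoing, with zero far field. By (\ref{interp}), it vanishes near infinity. Thus $f$ annihilates $\mathcal H_s$, and the Hahn--Banach theorem gives the density.
\end{proof}

\begin{lemma}\label{schur}
If $\sigma\ge\eps_0/2$ and $|s|$ is large, then every continuous linear map $Q\colon\mathcal H_s\to\mathcal H_s$ commuting with $\Gamma$ is a scalar.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $s$. By continuity and cocompactness, $|Qu(x)|\le C\sup_{B(x,C)}|u|$. Hence, $u=QK_s(\cdot,\xi)$ satisfies $|u|+|\nabla u|\le C|K_s(\cdot,\xi)|$. Let $\chi_l$ be a cutoff which falls from $1$ to $0$ in $l\le r\le l+1$. Then
\[
u(x)-K_s(x,\xi)u(o)=\int\big(K_s(x,w)-K_s(x,\xi)\big)G_s(o,w)P_s(\chi_lu)(w)\,dw.
\]
Consider the part where $(w|\xi)=j+O(1)$, and let $p_j\in[o,\xi)$ satisfy $r(p_j)=j$. There the first factor is $O(e^{-\alpha j})$. By (\ref{additive}), $|G_s(o,w)K_s(w,\xi)|\le C|G_s(w,p_j)|^2$, whose integral over this part is $O(e^{-\sigma(l-j)})$. The sum over $j$ tends to zero as $l\to\infty$. So $K_s(\cdot,\xi)$ is an eigenvector of $Q$. The eigenvalue is a continuous invariant function of $\xi$, and thus constant. Now apply Lemma \ref{runge}.
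\end{proof}

On the imaginary axis, an exponential bound improves to a polynomial one at a fixed distance.

\begin{lemma}\label{axis}
Given $R_0$ and $C_1$, there are $R_1$ and $C$ with the following property. Let $s=i\tau$ with $|\tau|\ge C$, and let $w$ be outgoing on $\{r>R_0\}$, with $\|w\|_*\le e^{C_1|\tau|}$ and $|\widehat w|\le C_1$. Then $|w|\le|\tau|^C|G_s(\cdot,o)|$ on $\{r\ge R_1\}$.
\end{lemma}

\begin{proof}
Put $\mu_0=\alpha/4$. Take a radial weight with $\phi'=\mu_0+m$, where
\[
m'=-\eps mF,\qquad F=1+\frac{m\tau^2}{\tau^2+m^3},\qquad m(R_0+3)=(C_1+1)|\tau|.
\]
Then $\varrho=\mu=\phi'$, and we may take $k=\eps mF$. We have $F\le1+m$, $F^3\le C\tau^2$, $\varrho^2F\le\varrho^2+4\tau^2$, and $|m^{(j)}|\le C\eps mF^j$ for $1\le j\le3$. Hence, $k\le\varrho^2/4$ and $\mathcal E\le C\eps\Lambda+C\varrho$. So Lemma \ref{carleman} applies for small $\eps$ and large $|\tau|$.

Since $1/F\le1/m+m^2/\tau^2$, the function $m$ reaches $1$ before a radius $R'\ge R_0+3$ which is independent of $\tau$. Normalize $\phi(R')=0$. Then $\phi\le-(C_1+1)|\tau|$ for $r\le R_0+2$, and $\phi=\mu_0r+O(1)$ for $r\ge R'$.

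Let $Y$ be the $L^2$ norm of $w$ on $R'\le r\le R'+3$. By (\ref{repr}) and (\ref{kernels}),
\[
|w|\le\big(C_1+|\tau|^CYe^{-\alpha r}\big)|G_s(\cdot,o)|\qquad\text{for }r\ge R_1:=R'+10.
\]
Cut $w$ off in $R_0+1\le r\le R_0+2$ and in $l\le r\le l+1$. The Carleman estimate gives $Y\le|\tau|^Ce^{2\mu_0l}(1+Ye^{-\alpha l})$. Taking for $l$ a large multiple of $\log|\tau|$, we find that $Y$ is bounded by a power of $|\tau|$.
\end{proof}

\section{Transplantation of solutions}\label{S6}

In this section and the next, we work under the assumption of Theorem \ref{green}. The manifolds have the same dimension, since they are closed and homotopy equivalent. Fix a continuous equivariant map $\Phi\colon X_1\to X_2$. It is a quasi-isometry, and we use it to identify $\partial X_1$ with $\partial X_2$. Superscripts indicate the manifold.

\begin{lemma}\label{match}
After rescaling $S_1$ and $S_2$ and shrinking $\Omega$, there is a holomorphic function $\varsigma(s)=s+O(1/|s|)$ on $\Omega$, with $L^1_{-\varsigma^2}=L^2_{-s^2}$. It satisfies $\varsigma(-s)=-\varsigma(s)$ for $|\sigma|<\eps_0$. Moreover,
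\begin{equation}\label{gauge}
\Theta^1_\varsigma(\xi,\eta)=c_s(\xi)c_s(\eta)\Theta^2_s(\xi,\eta),\qquad K^1_\varsigma(\gamma^{-1}o_1,\xi)=\frac{c_s(\xi)}{c_s(\gamma\xi)}K^2_s(\gamma^{-1}o_2,\xi).
\end{equation}
Here $c_s(\xi)=\exp(s\beta_0(\xi)+O(1))$ is holomorphic in $s$ and continuous in $\xi$, and $\beta_0$ is a continuous function with
\begin{equation}\label{beta}
\beta_0(\xi)+\beta_0(\eta)=2(\xi|\eta)_{o_1}-2(\xi|\eta)_{o_2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\gamma_0\ne1$. By Lemma \ref{analytic} and (\ref{length}), the equation $L^1_{\lambda_1}(\gamma_0)=L^2_{\lambda_2}(\gamma_0)$ defines an analytic curve through the accumulation point, along which both $\lambda_i$ run to $-\infty$. By the identity theorem, $L^1_{\lambda_1}=L^2_{\lambda_2}$ along this curve.

Write $\lambda_1=-\varsigma^2$ and $\lambda_2=-s^2$. From (\ref{length}), we get $\varsigma=as+a'+O(1/s)$, and then $\ell^2=a\ell^1$ and $j^2=j^1+2a'\ell^1$. We rescale so that $a=1$ and both curvatures are at most $-1$. For each $i$, the series $\sum e^{-j^i(\gamma)-t\ell(\gamma)}$ over closed geodesics has abscissa of convergence $0$, since the geometric potential has pressure zero \cite{BR}. Thus $a'=0$. By (\ref{length}) and Rouch\'e's theorem, the equation for $\gamma_0$ extends $\varsigma$ holomorphically to a smaller $\Omega$, with $\varsigma=s+O(1/|s|)$.

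On either manifold, we have $e^{-L(\gamma)}=G(o,\gamma o)\Theta(\gamma^{-1}o,\gamma_+)$ for large real $s$. If $\gamma$ and $\delta$ have distinct fixed points, then this yields
\[
\lim_{k\to\infty}e^{kL(\gamma)+kL(\delta)-L(\gamma^k\delta^k)}=\frac{\Theta(\gamma_-,\delta_+)\Theta(\delta_-,\gamma_+)}{\Theta(\gamma_-,\gamma_+)\Theta(\delta_-,\delta_+)}.
\]
Pairs of fixed points are dense, so $\Theta^1_\varsigma$ and $\Theta^2_s$ have the same cross ratios. With $\Xi=\log\Theta^1_\varsigma-\log\Theta^2_s$, it follows that
\[
2\log c_s(\xi):=\Xi(\xi,\eta)+\Xi(\xi,\zeta)-\Xi(\eta,\zeta)
\]
does not depend on $\eta$ and $\zeta$, first for real $s$ and then on $\Omega$. This gives the first identity in (\ref{gauge}). The asymptotics of $c_s$ and (\ref{beta}) follow from (\ref{asymp}). The second identity follows from the first and the rule
\[
\Theta(\gamma\xi,\gamma\eta)K(\gamma^{-1}o,\xi)K(\gamma^{-1}o,\eta)=\Theta(\xi,\eta),
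\]
the sign being fixed by positivity for real $s$.

Choosing $\xi$ away from $\gamma^{-1}o_i$ in (\ref{gauge}), we see that $|G^1_\varsigma(\gamma o_1,o_1)|\asymp|G^2_s(\gamma o_2,o_2)|$ for fixed $s$. By Lemma \ref{L2}, near the imaginary axis, $\Re\varsigma>0$ if and only if $\sigma>0$. Hence, $\varsigma$ preserves that axis. Since it commutes with complex conjugation, it is odd.
\end{proof}

From now on, the kernels on $X_1$ are taken at $\varsigma(s)$, those on $X_2$ are taken at $s$, and we often omit the parameter. We next construct a Green function with one variable on each manifold.

\begin{proposition}\label{transplant}
There are $R_0$ and, for $s\in\Omega$, an invariant function $w_s(x,y)$ on $\{d(\Phi x,y)>R_0\}\subset X_1\times X_2$, holomorphic in $s$, such that:
\begin{enumerate}
\item $w_s(x,\cdot)$ solves $(S_2+s^2)w=0$, and is outgoing near infinity with far field $K^1(x,\cdot)/c$;
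\item $w_s(\cdot,y)$ solves $(S_1+\varsigma^2)w=0$, and is outgoing near infinity with far field $cK^2(y,\cdot)$.
\end{enumerate}
For $x$ in a compact set, $\|w_s(x,\cdot)\|_*\le e^{C|s|}$ outside a ball independent of $s$, and likewise for $w_s(\cdot,y)$.
\end{proposition}

\begin{proof}
We first construct a solution with the required far field near a point $\xi_0\in\partial X_2$, for $x$ near a point $x_0$. The far field of $w\circ\gamma^{-1}$ at $\gamma\xi$ is $\widehat w(\xi)/K(\gamma^{-1}o,\xi)$. So by (\ref{gauge}), the problem is $\Gamma$-invariant. Translating, we may assume that $(x_0|\xi_0)\le C$ while $r(x_0)$ is as large as we wish.

Then there are disjoint closed sets $\Sigma_1,\Sigma_2\subset\partial X_1$ as follows. The set $\Sigma_2$ is a neighborhood of $\xi_0$. The set $\Sigma_1$ contains the shadows of all points $x$ within distance $1$ of the ray $[x_0,\xi_{x_0})$, and (\ref{kernels}) applies to $\Theta^1$ on $U(x)\times\Sigma_2$ for these points.

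Let $\nu$ be a finitely supported measure on $\Sigma_2$. Apply (\ref{interp}) with $\eta=1/4$ to $\int K^1(\cdot,\xi)d\nu(\xi)$. For every $k\ge0$, this gives
\[
\Big|\int K^1(x,\xi)d\nu(\xi)\Big|\le e^{C|s|}\Big(2^k\sup_{\Sigma_1}\Big|\int\Theta^1(\cdot,\xi)d\nu(\xi)\Big|+2^{-3k}\|\nu\|\Big).
\]
By the Hahn--Banach theorem, there are measures $m_k$ on $\Sigma_1$ with
\begin{equation}\label{HB}
\|m_k\|\le e^{C|s|}2^k,\qquad\sup_{\Sigma_2}\Big|K^1(x,\cdot)-\int\Theta^1(\eta,\cdot)dm_k(\eta)\Big|\le e^{C|s|}2^{-3k}.
\end{equation}

On $X_2$, put $u_k=\int c(\eta)K^2(\cdot,\eta)dm_k(\eta)$ and $v_k=u_k/G^2(\cdot,o_2)$. By (\ref{gauge}) and (\ref{HB}), the far field of $u_k$ on $\Sigma_2$ is within $e^{C|s|}2^{-3k}$ of $K^1(x,\cdot)/c$. Apply (\ref{interp}) to $u_{k+1}-u_k$. On a neighborhood of $\xi_0$ which is independent of $s$, we obtain $|v_{k+1}-v_k|\le e^{C|s|}2^{-2k}$. On the other hand, (\ref{kernels}) gives $|v_k(y)-v_k(y')|\le e^{C|s|}2^ke^{-\alpha(y|y')}$. The geometric mean of these bounds shows that $\|u_{k+1}-u_k\|_*\le e^{C|s|}2^{-k/2}$. Hence, $u_k$ converges to an outgoing solution with the required far field and bound.

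By (\ref{interp}), such local solutions agree on overlaps, outside a ball independent of $s$. By compactness, they define $w_s(x,\cdot)$ for $x$ in a compact fundamental domain. Uniqueness and (\ref{gauge}) show that this extends to an invariant function satisfying (1).

Interchanging the manifolds gives a function $w'_s$ satisfying (2). To compare the two, take $y$ close to $\xi_0$ in the situation above. We obtain measures $m'_k$ on $\Sigma_2$ of mass $O(2^k)$, such that $\int\Theta^1(\cdot,\xi)dm'_k(\xi)=cK^2(y,\cdot)+O(2^{-3k})$ on $\Sigma_1$. The solutions $u'_k=\int K^1(\cdot,\xi)dm'_k(\xi)$ converge near the ray $[x_0,\xi_{x_0})$. Their limit equals $w'_s(\cdot,y)$ far out by (\ref{interp}), and hence near the whole ray by ordinary unique continuation. Both $u_k(y)$ and $u'_k(x)$ equal $\iint\Theta^1dm_k\,dm'_k+O(2^{-2k})$. Thus $w_s=w'_s$, after increasing $R_0$.

It remains to prove holomorphy. The uniform bounds and uniqueness show that $w_s$ is continuous in $s$. Let $\mathbb D$ be a small disc about $s_0\in\Omega$. Let $[w](y)$ be the class of $s\mapsto w_s(x,y)$ in the quotient of $L^2(\mathbb D)$ by its holomorphic functions. Multiplication by $s^2-s_0^2$ has norm at most $1$ on this Hilbert space, so $|P_{s_0}[w]|\le|[w]|$. The function $G^2_s(y,o_2)K^1_\varsigma(x,\xi_y)/c_s(\xi_y)$ is holomorphic in $s$. Hence, by (\ref{form}),
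\[
|[w](y)|\le Ce^{-\alpha r/2}\sup_{\mathbb D}|G^2_s(y,o_2)|\le Ce^{-\alpha r/4}|G^2_{s_0}(y,o_2)|.
\]
Proposition \ref{three}, with $\delta\to0$, shows that $[w]=0$ outside a ball independent of $s_0$.
\end{proof}

The difference $G_s-G_{-s}$ of two fundamental solutions has no singularity. The transplanted Green function has the same property, up to a sign.

\begin{proposition}\label{even}
There is $\epsilon\in\{\pm1\}$ such that, for every $x$ and all large $|\tau|$, the function $w_{i\tau}(x,\cdot)-\epsilon w_{-i\tau}(x,\cdot)$ extends to a solution on all of $X_2$.
\end{proposition}

\begin{proof}
For $u\in\mathcal H^2_s$, put
\[
\mathcal T_su(x)=\int_{X_2}u\,P_s(\chi w_s(x,\cdot)),
\]
with a cutoff $\chi$ as in (\ref{repr}). This does not depend on $\chi$, and $\mathcal T_s$ is continuous for locally uniform convergence. By (\ref{repr}), it maps $c(\xi)K^2(\cdot,\xi)$ to $K^1(\cdot,\xi)$. By Lemma \ref{runge} and (\ref{gauge}), it is an equivariant isomorphism $\mathcal H^2_s\to\mathcal H^1_\varsigma$. Its inverse is given by the analogous formula with $w_s(\cdot,y)$.

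Let $\eps_0/2<\sigma<\eps_0$, with $\tau$ large. Since $\varsigma$ is odd, $\mathcal T_s$ and $\mathcal T_{-s}$ act between the same spaces. By Lemma \ref{schur}, $\mathcal T_{-s}=\epsilon\mathcal T_s$ for some scalar $\epsilon=\epsilon(s)$. Put $F=w_{-s}-\epsilon w_s$. Then $P_s(\chi F(x,\cdot))$ annihilates $\mathcal H^2_s$. By Lemma \ref{runge} and ordinary unique continuation, $F(x,\cdot)$ extends to a solution on $X_2$.

As $s^2\notin\mathbb R$, this extension is obtained from its values on a large sphere by solving a Dirichlet problem. Therefore, it also solves $(S_1+\varsigma^2)F=0$ in $x$, on all of $X_1$. The formula for the inverses now gives $\mathcal T_{-s}^{-1}=\epsilon\mathcal T_s^{-1}$. Hence, $\epsilon^2=1$.

The function $\mathcal T_{-s}K^2_s(\cdot,\xi)$ is holomorphic in the half-strip where $|\sigma|<\eps_0$ and $\tau$ is large. So $\epsilon$ is constant, and by density $\mathcal T_{-s}=\epsilon\mathcal T_s$ throughout the half-strip. On the imaginary axis, Lemma \ref{runge} gives the extension. The case $\tau<0$ follows by symmetry.
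\end{proof}

\section{Construction of the isometry}\label{S7}

We use the following quantitative form of Tataru's unique continuation theorem, due to Laurent and L\'eautaud \cite[Theorems 1.1 and 6.1]{LL}. Let $B$ be a compact Riemannian manifold with boundary, let $O\subset B$ be open and non-empty, and let $T>\sup_Bd(\cdot,O)$. Then every finite energy solution of $(\partial_t^2+S)z=0$ with Dirichlet boundary conditions satisfies, for all large $\mu$,
\begin{equation}\label{LL}
\|(z,\partial_tz)(0)\|_{L^2\times H^{-1}}\le Ce^{C\mu}\|z\|_{L^2((-T,T),H^1(O))}+C\mu^{-1}\|(z,\partial_tz)(0)\|_{H^1\times L^2}.
\end{equation}

\begin{lemma}\label{smooth}
In this situation, assume that $O$ contains a neighborhood of $\partial B$. Let $u\in C^2([-T,T],H^1(B))$ solve $(\partial_t^2+S)u=0$, and assume that $\|\partial_t^ju(t)\|_{H^1(O)}\le C^{j+1}$ for all $j$ and $|t|<T$. Then $u\in C^\infty((-T,T),H^1(B))$.
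\end{lemma}

\begin{proof}
Let $\chi$ vanish near $\partial B$ and equal $1$ near $B\smallsetminus O$. Then $F=(\partial_t^2+S)(\chi u)$ satisfies $\|\partial_t^jF\|_{L^2}\le C_1^{j+1}$. Let $\Pi$ be the projection onto the Dirichlet eigenspaces with eigenvalue at most $4C_1^2$, and put
\[
z=(1-\Pi)\chi u-\sum_{j\ge0}(-1)^jS^{-j-1}(1-\Pi)\partial_t^{2j}F.
\]
The time derivatives of the series are bounded by $C^{j+1}$ in $H^1(B)$. So are those of $\Pi\chi u$, which solves a finite system of ordinary differential equations. Thus $z$ is a Dirichlet solution which satisfies the same assumption on $O$ as $u$, and it suffices to show that $z$ is smooth.

Write $z=\sum e^{i\omega t}z_\omega$, and consider the measure $m=\sum\|z_\omega\|_{L^2}^2\delta_{|\omega|}$. Choose $0<\eps<1$ with $T-\eps>\sup d(\cdot,O)$, and put
\[
\psi_k(\omega)=\omega^k\Big(\frac{\sin(\eps\omega/2k)}{\eps\omega/2k}\Big)^{2k}.
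\]
Up to a factor of modulus one, $\psi_k(-i\partial_t)$ is the $k$-th derivative followed by convolution with a probability measure on $[-\eps,\eps]$. Apply (\ref{LL}) to $\psi_k(-i\partial_t)z$ on $(-T+\eps,T-\eps)$. After rescaling $\mu$, we obtain
\[
\int\psi_k^2\,dm\le C^{k+1}e^{C\mu}+\mu^{-2}\int\omega^2\psi_k^2\,dm.
\]
Take $\mu=Ak$, with $A$ large. The part $\omega\le\mu/2$ of the last integral is absorbed on the left. For $\omega>\mu/2$, we have $\psi_k\le(8k/\eps^2A)^k$, while $\psi_k\ge(k/4)^k$ on $[k/2,k]$. Therefore,
\[
m([k/2,k])\le C^{k+1}e^{CAk}(4/k)^{2k}+C\,(32/\eps^2A)^{2k}.
\]
This decays exponentially in $k$, so $z$ is smooth.
\end{proof}

\begin{proposition}\label{point}
For every $x\in X_1$, there is $y\in X_2$ with $b^2_\xi(y)=b^1_\xi(x)+\beta_0(\xi)$ for all $\xi$.
\end{proposition}

\begin{proof}
Put $\beta(\xi)=b^1_\xi(x)+\beta_0(\xi)$ and $w_s=w_s(x,\cdot)$. By (\ref{asymp}) and Lemma \ref{match},
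\begin{equation}\label{far}
\widehat w_s(\xi)=\exp(-s\beta(\xi)+O(1)).
\end{equation}
On $X_2$, consider the function
\[
D(y)=\max_\xi\big(\beta(\xi)-b^2_\xi(y)\big).
\]
It satisfies $D(y)=r(y)+\beta(\xi_y)+o(1)$ at infinity. It increases at unit speed along the ray from $y$ to a maximizing $\xi$.

We claim that $\min D\le0$. Assume to the contrary that $\min D=3\eps>0$. For large real $s$, apply (\ref{interp}) with small $\eta$, using (\ref{far}) and $\|w_s\|_*\le e^{Cs}$. Since shadows shrink as $r(y)\to\infty$, there is $R_2$ such that $|w_s(y)|\le C_ye^{-s(D(y)-\eps)}$ for $r(y)\ge R_2-1$. On the imaginary axis, Lemma \ref{axis} gives a polynomial bound, after increasing $R_2$. The function $w_s(y)$ is of exponential type on $\Omega$. The Phragm\'en--Lindel\"of theorem in the two quadrants, followed by interior estimates, yields
\begin{equation}\label{PL}
|w_s(y)|+|\nabla w_s(y)|\le C_y|s|^{N}e^{-\sigma(D(y)-\eps)}\qquad(\sigma\ge0,\ |s|\ge C_2,\ r(y)\ge R_2).
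\end{equation}
Here $C_y$ is locally bounded, and $N$ and $C_2$ are independent of $y$.

Fix a large integer $k$ with $(-1)^k=\epsilon$, the sign from Proposition \ref{even}, and put $\widetilde w_s=s^{-k}w_s$. Let $\mathcal C$ be the imaginary axis, oriented upwards, with the segment $|\tau|\le C_2$ replaced by a semicircle on its right. For $r(y)\ge R_2$, define
\[
u^+(t,y)=\frac1{2\pi i}\int_{\mathcal C}e^{st}\widetilde w_s(y)\,ds.
\]
By (\ref{PL}), we may close the contour to the right when $t<D(y)-\eps$. So $u^+(t,y)=0$ for these $t$. Moreover, $u^+(t)-u^+(-t)=u(t)+a(t)$, where the contribution $a$ of the semicircle is entire of exponential type in $t$, and
\[
u(t)=\frac1{2\pi}\int_{|\tau|>C_2}e^{i\tau t}\big(\widetilde w_{i\tau}-\widetilde w_{-i\tau}\big)\,d\tau.
\]

By Proposition \ref{even}, the integrand extends to a solution on $X_2$. The polynomial bound persists inside. Indeed, (\ref{comm}) with the strictly convex weight $\phi=r^2$ gives $|\tau|\|f\|_{L^2}\le C\|P_{i\tau}f\|_{L^2}$ for $f$ supported in a fixed ball and $|\tau|$ large. We apply this to the solution, cut off in $R_2\le r\le R_2+1$. Hence, for $k$ large, $u$ extends to a solution of the wave equation on $\mathbb R\times X_2$, of class $C^2$ with values in $H^1_{\mathrm{loc}}$.

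Now let $l$ be large, let $B$ be a ball containing $\{D\le l+1\}$, and put $O=B\cap\{D>l\}$. Every point of $B$ is within distance $l-3\eps$ of $O$. On $O$, we have $u=-a$ for $|t|<l-\eps$. By Lemma \ref{smooth}, $u$ is smooth for $|t|<l-\eps$, with values in $H^1(B)$.

Consider the fixed annulus $\mathcal A=\{R_2\le r\le R_2+1\}$. Since $u^+$ vanishes for $t<2\eps$, it follows that $u^+$ is smooth for all $t<l-\eps$, with values in $H^1(\mathcal A)$. Also, $\|u^+(t)\|_{H^1(\mathcal A)}\le Ce^{C_2t}$, and
\[
\widetilde w_s=\int_0^\infty e^{-st}u^+(t)\,dt\qquad(\sigma>C_2).
\]
Let $s$ tend to infinity along the curve $\sigma=\log|s|$. Split this integral by a cutoff in $l/2\le t\le l/2+1$. The early part decays faster than any power of $|s|$, by integration by parts. The late part is $O(|s|^{-l/2})$. From (\ref{repr}) and (\ref{asymp}), we conclude that $\widehat w_s=O(|s|^{C-l/2})$ along this curve, with $C$ independent of $l$. For large $l$, this contradicts (\ref{far}), and the claim follows.

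Thus there is $y$ with $b^2_\xi(y)\ge\beta(\xi)$ for all $\xi$. Given $\xi$, let $\eta$ be the opposite endpoint of the geodesic through $y$ and $\xi$. By (\ref{beta}),
\[
0=2(\xi|\eta)_y=2(\xi|\eta)_x+\big(b^2_\xi(y)-\beta(\xi)\big)+\big(b^2_\eta(y)-\beta(\eta)\big).
\]
All three terms are non-negative, so $b^2_\xi(y)=\beta(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
Rescale as in Lemma \ref{match}. On a Hadamard manifold, we have $d(x,x')=\max_\xi|b_\xi(x)-b_\xi(x')|$. Hence, the point $y$ in Proposition \ref{point} is unique, and the map $x\mapsto y$ preserves distances. Since the manifolds are complete and of the same dimension, it is a Riemannian isometry. By (\ref{beta}), it is characterized by $(\xi|\eta)_y=(\xi|\eta)_x$ for all $\xi\ne\eta$. So it is $\Gamma$-equivariant, and we use it to identify $M_1$ with $M_2$.

Compare the expansions (\ref{length}) in the identity $L^1_{-\varsigma^2}=L^2_{-s^2}$. We find that $2s(\varsigma-s)$ tends to a constant $b$, and that $\int_\gamma(V_2-V_1-b)=0$ for every closed geodesic. In negative curvature, a smooth function with this property vanishes \cite{CS}. Thus $V_2=V_1+b$. Undoing the rescaling completes the proof.
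\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Proposition \ref{reduction} with Theorem \ref{green}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, we have $S_2=aS_1+b$. The map $\lambda\mapsto a\lambda+b$ fixes $\lambda_0(S_1,\Gamma)$ and $\lambda_0(S_1,\{1\})$, which are distinct by \cite{Po}. Hence, $a=1$ and $b=0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{An} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, Ann. of Math. 125 (1987).
\bibitem{BMP1} W. Ballmann, H. Matthiesen and P. Polymerakis, On the bottom of spectra under coverings, arXiv:1701.02130.
\bibitem{BMP2} W. Ballmann, H. Matthiesen and P. Polymerakis, Bottom of spectra and amenability of coverings, arXiv:1803.07353.
\bibitem{BP} W. Ballmann and P. Polymerakis, Bottom of spectra and coverings, arXiv:1911.04371.
\bibitem{BeK} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), Comm. Partial Differential Equations 17 (1992).
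\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct. Anal. 5 (1995).
\bibitem{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, Invent. Math. 29 (1975).
\bibitem{Br1} R. Brooks, The fundamental group and the spectrum of the Laplacian, Comment. Math. Helv. 56 (1981).
\bibitem{Br2} R. Brooks, The bottom of the spectrum of a Riemannian covering, J. Reine Angew. Math. 357 (1985).
\bibitem{BK} K. Burns and A. Katok, Manifolds with non-positive curvature, Ergodic Theory Dynam. Systems 5 (1985).
\bibitem{CP} G. Cornelissen and N. Peyerimhoff, Twisted isospectrality, homological wideness and isometry, arXiv:2107.00253.
\bibitem{Cr} C. Croke, Rigidity for surfaces of non-positive curvature, Comment. Math. Helv. 65 (1990).
\bibitem{CS} C. Croke and V. Sharafutdinov, Spectral rigidity of a compact negatively curved manifold, Topology 37 (1998).
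\bibitem{Do} D. Dolgopyat, On decay of correlations in Anosov flows, Ann. of Math. 147 (1998).
\bibitem{GL} C. Guillarmou and T. Lefeuvre, The marked length spectrum of Anosov manifolds, Ann. of Math. 190 (2019).
\bibitem{Ha} U. Hamenst\"adt, Cocycles, symplectic structures and intersection, Geom. Funct. Anal. 9 (1999).
\bibitem{Ho} L. H\"ormander, The analysis of linear partial differential operators III, Springer, 1985.
\bibitem{LL} C. Laurent and M. L\'eautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, J. Eur. Math. Soc. 21 (2019).
\bibitem{Li} C. Liverani, On contact Anosov flows, Ann. of Math. 159 (2004).
\bibitem{Ma} R. Mazzeo, Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds, Amer. J. Math. 113 (1991).
\bibitem{Mo} V. Moretti, Proof of the symmetry of the off-diagonal heat-kernel and Hadamard's expansion coefficients in general $C^\infty$ Riemannian manifolds, Comm. Math. Phys. 208 (1999).
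\bibitem{Ot} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, Ann. of Math. 131 (1990).
\bibitem{Ot2} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, Rev. Mat. Iberoamericana 8 (1992).
\bibitem{Pi} R. Pinsky, Positive harmonic functions and diffusion, Cambridge University Press, 1995.
\bibitem{Po} P. Polymerakis, Coverings preserving the bottom of the spectrum, arXiv:1811.07844.
\bibitem{RT} T. Roblin and S. Tapie, Exposants critiques et moyennabilit\'e, in G\'eom\'etrie ergodique, Monogr. Enseign. Math. 43 (2013).
\bibitem{SB} A. S\'a Barreto, Radiation fields, scattering, and inverse scattering on asymptotically hyperbolic manifolds, Duke Math. J. 129 (2005).
\bibitem{Si} J. Siciak, Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$, Ann. Polon. Math. 22 (1969).
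\bibitem{Su} D. Sullivan, Related aspects of positivity in Riemannian geometry, J. Differential Geom. 25 (1987).
\bibitem{VW} A. Vasy and J. Wunsch, Absence of super-exponentially decaying eigenfunctions on Riemannian manifolds with pinched negative curvature, arXiv:math/0411001.
\bibitem{Vi} M.-F. Vign\'eras, Vari\'et\'es riemanniennes isospectrales et non isom\'etriques, Ann. of Math. 112 (1980).
\end{thebibliography}

\end{document}
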